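\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{teoalpha}{Theorem}
\renewcommand{\theteoalpha}{\Alph{teoalpha}}
\newtheorem{coralpha}[teoalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{exa}[teo]{Example}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\Abar}{\overline{\mathcal A}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

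\title[Base loci of Siegel cusp forms]{Base loci of Siegel cusp forms and the singularities of theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at every indecomposable principally polarized abelian variety of dimension $g\ge 2$, and for every $\epsilon>0$, there is a non-vanishing Siegel cusp form of slope less than $12-8/(g+2)+\epsilon$. More generally, we give a bound in terms of the dimension of the singular locus of the theta divisor, whose extreme cases are theorems of Weissauer and of Mumford. It follows that for slopes just below $12$, the base points in $\cA_g$ are exactly the products with an elliptic curve. We also obtain a slope inequality for families of abelian varieties, and explicit open subsets of $\cA_8$, $\cA_9$ and $\cA_{10}$ that are embedded by a pluricanonical map.
\end{abstract}

\maketitle

\section*{Introduction}

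Much of the birational geometry of the moduli space $\cA_g$ of complex principally polarized abelian varieties depends on how fast a Siegel modular form of given weight can vanish at the boundary. If $F\neq 0$ is a cusp form of weight $w$ for $\Sp_{2g}(\bbZ)$, and $b$ is the least exponent of $e^{2\pi i\tau_{11}}$ in its Fourier--Jacobi expansion, the ratio $w/b$ is called the \emph{slope} of $F$. By means of the Reid--Tai criterion, Tai \cite{Tai} showed that for $g\ge5$ a single form of slope less than $g+1$ forces $\cA_g$ to be of general type. To understand minimal and canonical models one needs to know more, namely where all the forms of small slope vanish simultaneously. For a principally polarized abelian variety $(A,\Theta)$ with period matrix $\tau$, we therefore set
$$
s(A,\Theta):=\inf\{\operatorname{slope}(F)\ :\ F \text{ is a cusp form with } F(\tau)\ne 0\}.
$$

Weissauer \cite{Wei} proved that $s(A,\Theta)\le 12$ always holds. This is an ingredient in the theorem of Shepherd-Barron \cite{SB} that the perfect cone compactification $\Abar_g$ is the canonical model of $\cA_g$ for $g\ge 12$. In this paper we consider the problem of locating the base points when the slope is less than $12$. This is the range that matters for the canonical models of $\cA_7,\dots,\cA_{10}$, for which no description is known; see \cite{Gru} for a survey. Our main result bounds $s(A,\Theta)$ in terms of the singularities of the theta divisor. The empty set is given dimension $-1$.

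\begin{teoalpha}\label{teoA}
Let $(A,\Theta)$ be a complex principally polarized abelian variety of dimension $g\ge2$, and let $2\le k\le g+1$. If $\dim\Sing\Theta\le g-k$, then
$$
s(A,\Theta)\ \le\ s_{g,k}:=12\cdot\frac{kg+2k-2}{k(g+k-1)}.
$$
In particular, if $(A,\Theta)$ is indecomposable, then
$$
s(A,\Theta)\le 12-\frac{8}{g+2}.
$$
\end{teoalpha}

The hypothesis is vacuous for $k=2$, since $\Theta$ is reduced, and $s_{g,2}=12$ is Weissauer's bound. For $k=g+1$ it says that $\Theta$ is smooth, and $s_{g,g+1}=6+12/(g+1)$ is the slope of the Andreotti--Mayer divisor, computed by Mumford \cite{Mum}. The second assertion is the case $k=3$, because the theta divisor of an indecomposable $(A,\Theta)$ is normal by Ein--Lazarsfeld \cite{EL}.

To our knowledge the cases $3\le k\le g$ are new for general $g$. There are much better bounds at a \emph{general} point of $\cA_g$ when $g$ is large, going back to Tai; for recent work on the asymptotic slope see Bakker--Grushevsky \cite{BG}. The point of Theorem \ref{teoA} is that it applies at every point of an explicit open set. For nef divisors and minimal models in small dimension we refer to Hulek--Sankaran \cite{HS} and Wang \cite{Wan}.

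As a first consequence, we determine when Weissauer's bound is attained. Let $\lambda$ and $D$ be the Hodge class and the boundary class on $\Abar_g$, so that forms of weight $w$ vanishing to order $b$ are sections of $w\lambda-bD$.

\begin{coralpha}\label{corB}
Let $g\ge 2$. One has $s(A,\Theta)=12$ if and only if $(A,\Theta)$ has an elliptic curve as a principally polarized factor. Moreover, there is an $\epsilon_g>0$ such that for every rational $s$ with $12-\epsilon_g<s<12$, the stable base locus of $s\lambda-D$ meets $\cA_g$ exactly in the image of $\cA_1\times\cA_{g-1}$.
\end{coralpha}

This should be compared with the study in \cite{SB} of the extremal ray spanned by $\Abar_1\times\{\text{point}\}$. For curves in $\Abar_g$ the statement is effective, and is an analogue of the slope inequality of Cornalba--Harris \cite{CH}.

\begin{coralpha}\label{corC}
Let $g\ge2$, and let $C\subset\Abar_g$ be a complete irreducible curve whose general point is an abelian variety with no principally polarized elliptic factor. Then
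$$
D\cdot C\le\Big(12-\frac 8{g+2}\Big)\lambda\cdot C.
$$
\end{coralpha}

For the canonical class we obtain the following.

\begin{coralpha}\label{corD}
A suitable pluricanonical map of a smooth projective model of $\cA_g$ restricts to an embedding of the open subset of $\cA_g$ on which
$$
\dim\Sing\Theta\le
\begin{cases}
6&\text{if } g=10,\\
4&\text{if } g=9,\\
2&\text{if } g=8.
\end{cases}
$$
\end{coralpha}

For $g=10$, the only points left out are the products and those where $\Sing\Theta$ has codimension three in $A$; the latter are conjectured to be the hyperelliptic Jacobians. We stress that we do not construct the canonical models. Our results say nothing about base points in the boundary of $\Abar_g$, and we do not decide which of the points excluded in Corollary \ref{corD} are base points.

Theorem \ref{teoA} is proved by taking the resultant of the theta function, $k-1$ of its directional derivatives, and $g+1-k$ theta functions of high level. This is a vector-valued modular form, which is non-zero at $(A,\Theta)$ when $\dim\Sing\Theta\le g-k$. It vanishes to high order at the boundary because the first $k$ of these functions become small in the same region of a degenerating abelian variety. To extract a scalar form that is still non-zero at $(A,\Theta)$, we show that the resultant is semistable for $\SL_g$. The reason is that the Gauss map of $\Theta$ is balanced, which in turn comes from the symmetry of the second fundamental form.

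The use of semistability to produce effective divisors is due to Cornalba--Harris \cite{CH} and Bost \cite{Bos}, and the relation between balanced cycles and semistability to Zhang \cite{Zha}. The average of $\log\|\theta\|$ over $A$, which is the first term in the norm of our resultant, was studied by Autissier \cite{Aut} and de Jong--Shokrieh \cite{dJS}.

Section \ref{S:prelim} collects the facts we need on theta functions and resultants. The theta resultant is introduced in Section \ref{S:res}, and its decay at the boundary is estimated in Section \ref{S:bdry}. Section \ref{S:ss} is devoted to the Gauss map and to semistability. We prove the results above in Section \ref{S:proofs}, and discuss their sharpness in Section \ref{S:exa}.

\section{Preliminaries on theta functions and resultants}\label{S:prelim}

We work over $\bbC$, assume $g\ge 2$, and write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

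\subsection{Theta functions}\label{SS:theta}
We follow \cite{Igu}. For $\tau$ in the Siegel upper half space $\bbH_g$, put $Y=\operatorname{Im}\tau$, $V=\bbC^g$ and $A_\tau=V/(\tau\bbZ^g+\bbZ^g)$. We write $z\in V$ as $z=\tau x+y$ with $x,y\in\bbR^g$. The principal polarization is represented by
$$
\mu=dd^c(2\pi\, x^TYx)=2i\sum_{a,b}Y_{ab}\,\partial x_a\wedge\bar\partial x_b=\frac i2\sum_{a,b}(Y^{-1})_{ab}\,dz_a\wedge d\bar z_b,
\qquad \int_{A_\tau}\mu^g=g!.
$$
Let $M$ be the line bundle on $A_\tau$ such that the sections of $M^n$ are the entire functions with
$$
s(z+\tau a+b)=\exp\big(-2\pi in(a^T\tau a+2a^Tz)\big)\,s(z)\qquad (a,b\in\bbZ^g).
$$
We give $M^n$ the metric $\|s\|=|s|\exp(-2\pi n\,x^TYx)$, whose curvature form is $2n\mu$.

For a characteristic $\alpha=(\alpha',\alpha'')\in\{0,\frac12\}^{2g}$, put
$$
\theta_\alpha=\sum_{a\in\bbZ^g+\alpha'}e_a,\qquad e_a=\exp\big(\pi i\,a^T\tau a+2\pi i\,a^T(z+\alpha'')\big).
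$$
Its divisor $\Theta_\alpha$ is a translate of $\Theta$, and $\theta_\alpha^2$ is a section of $M$. For $v\in V$, so is
\begin{equation}\label{E:wp}
\wp_{\alpha,v}:=(\partial_v\theta_\alpha)^2-\theta_\alpha\,\partial_v^2\theta_\alpha=2\pi^2\sum_{a,b\in\bbZ^g+\alpha'}\big((a-b)^Tv\big)^2e_ae_b,
\end{equation}
because $\partial_v^2\log\theta_\alpha$ is periodic. On $\Theta_\alpha$ we have $\wp_{\alpha,v}=(\partial_v\theta_\alpha)^2=\frac12\partial_v^2(\theta_\alpha^2)$.

Fix $n\ge 2$, so that $M^n$ is very ample. The functions
$$
\sum_{a\in\bbZ^g+c}\exp\big(2\pi in(a^T\tau a+2a^Tz)\big),\qquad c\in\tfrac1{2n}\bbZ^g/\bbZ^g,
$$
are a basis of $H^0(M^n)$. For $f\in W:=\bbC^{(2n)^g}$ we denote by $\vartheta_f$ the corresponding linear combination.

We use the theta transformation formula in the following form. Let $\gamma=\left(\begin{smallmatrix}*&*\\ \mathsf c&\mathsf d\end{smallmatrix}\right)\in\Sp_{2g}(\bbZ)$ and $J=\mathsf c\tau+\mathsf d$. The isomorphism $A_\tau\to A_{\gamma\tau}$, $z\mapsto (J^T)^{-1}z$, lifts to an isometry of the bundles $M$, under which
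\begin{equation}\label{E:trans}
\theta^2_\alpha \ \text{ pulls back to }\ \zeta\det(J)\,\theta^2_{\alpha_\gamma},\qquad
\vartheta_f\ \text{ pulls back to }\ \det(J)^{1/2}\,\vartheta_{U_\gamma f}.
\end{equation}
Here $\zeta$ is a root of unity, $\alpha_\gamma$ is a characteristic and $U_\gamma$ is a unitary matrix, all independent of $\tau$. There is a subgroup $\Gamma\subset\Sp_{2g}(\bbZ)$ of finite index such that for $\gamma\in\Gamma$ we have $\alpha_\gamma=\alpha$ and $U_\gamma$ is a scalar.

\subsection{Resultants}\label{SS:Del}
Let $X$ be a smooth projective scheme of pure dimension $d$, and let $L_0,\dots,L_d$ be ample, globally generated line bundles with smooth Hermitian metrics. Their Deligne pairing $\langle L_0,\dots,L_d\rangle$ is a Hermitian line, and sections $s_j\in H^0(L_j)$ have a \emph{resultant} $\Res(s_0,\dots,s_d)$ in this line. We need the following properties; see \cite{Del,Elk} and \cite[\S1]{Zha}.

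\begin{enumerate}[(R1)]
\item The resultant is a polynomial, homogeneous in $s_j$ of degree $\prod_{l\ne j}c_1(L_l)$. It vanishes exactly when the $s_j$ have a common zero.
\item If the $s_j$ have no common zero, put $Z_0=X$ and $Z_{j+1}=Z_j\cdot\operatorname{div}(s_j)$; these intersections are proper by ampleness. Then
$$
\log\|\Res(s_0,\dots,s_d)\|=\sum_{j=0}^d\int_{Z_j}\log\|s_j\|\ c_1(L_{j+1})\wedge\dots\wedge c_1(L_d),
$$
and this number does not depend on the order of the pairs $(L_j,s_j)$.
\item Multiplying the metric of $L_j$ by $e^{u}$ adds $\int_Xu\bigwedge_{l\ne j}c_1(L_l)$ to $\log\|\Res\|$.
\item In a smooth projective family, the pairings form a Hermitian holomorphic line bundle, whose curvature is the fiber integral of $c_1(L_0)\wedge\dots\wedge c_1(L_d)$. Resultants of holomorphically varying sections are holomorphic.
\end{enumerate}

\section{The theta resultant}\label{S:res}

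Fix $2\le k\le g+1$, and put
$$
r=g+1-k,\qquad N=2^gn^rg!.
$$
On the family of the $A_\tau$ over $\bbH_g$, take the Deligne pairing of $k$ copies of $M$ and $r$ copies of $M^n$. On the total space, the curvature of $M$ is a constant multiple of $\sum_a dx_a\wedge dy_a$, so its $(g+1)$-st power is zero. By (R4) the pairing is flat. As $\bbH_g$ is simply connected, the pairing has a holomorphic section of norm one, which we use to regard resultants as complex numbers.

\begin{defi}
For $\mathbf v=(v_1,\dots,v_{k-1})\in V^{k-1}$ and $\mathbf f=(f_1,\dots,f_r)\in W^r$, the \emph{theta resultant} is
$$
R_\alpha(\tau;\mathbf v,\mathbf f):=\Res\big(\theta_\alpha^2,\ \wp_{\alpha,v_1},\dots,\wp_{\alpha,v_{k-1}},\ \vartheta_{f_1},\dots,\vartheta_{f_r}\big).
$$
\end{defi}

By (R1), it is a polynomial in $(\mathbf v,\mathbf f)$, homogeneous of degree $2N$ in each $v_i$ and of degree $N/n$ in each $f_j$. Let $\cP$ be the finite-dimensional space of such polynomials, so that $R_\alpha$ is a holomorphic map $\bbH_g\to\cP$. For $P\in\cP$ and $\sigma\in\GL(V)$ we write $P^\sigma(\mathbf v,\mathbf f)=P(\sigma\mathbf v,\mathbf f)$.

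\begin{lem}\label{L:mod}
For $\gamma\in\Sp_{2g}(\bbZ)$ there is a constant $\chi$ with $|\chi|=1$ such that
$$
R_\alpha(\gamma\tau;\mathbf v,\mathbf f)=\chi\,\det(J)^{N(k+\frac r{2n})}\,R_{\alpha_\gamma}(\tau;J^T\mathbf v,U_\gamma\mathbf f).
$$
\end{lem}

\begin{proof}
The exponent is an integer and both sides are holomorphic on the connected manifold $\bbH_g\times V^{k-1}\times W^r$. So it is enough to compare absolute values. By (R2), the norm of the resultant is preserved by isometries, and depends on the sections $\wp_{\alpha,v_i}$ only through their restrictions to $\Theta_\alpha$. There $\wp_{\alpha,v}$ is half the second derivative of the section $\theta_\alpha^2$, which is intrinsically defined along its double zero. The vector $v$ on $A_{\gamma\tau}$ corresponds to $J^Tv$ on $A_\tau$. Hence $\wp_{\alpha,v}$ pulls back, along the theta divisor, to $\zeta\det(J)\,\wp_{\alpha_\gamma,J^Tv}$. The formula now follows from \eqref{E:trans} and (R1).
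\end{proof}

\section{The theta resultant near the boundary}\label{S:bdry}

Let $E_{11}$ be the matrix whose only non-zero entry is a $1$ in position $(1,1)$. In this section we bound $R_\alpha$ along the rays $\tau_t=\tau+itE_{11}$, $t\ge0$.

\begin{pro}\label{P:bdry}
For every $\tau\in\bbH_g$, every $\alpha$ and every norm on $\cP$,
$$
\limsup_{t\to\infty}\frac{\log\|R_\alpha(\tau_t)\|}{2\pi t}\le -\,N\,\frac{k(g+k-1)}{12g}.
$$
\end{pro}

\begin{proof}
We work on $A_{\tau_t}$, with $z=\tau_tx+y$ and $Y_t=Y+tE_{11}$. We let $\mathbf v$ and $\mathbf f$ range over fixed bounded sets, and write $C$ for constants independent of $t$, $z$, $\mathbf v$ and $\mathbf f$.

Let $\delta(x_1)$ be the distance from $x_1+\alpha_1'$ to $\bbZ$. For $a\in\bbZ^g+\alpha'$,
$$
|e_a|\,e^{-\pi x^TY_tx}=e^{-\pi(a+x)^TY_t(a+x)}\le e^{-\pi t\delta(x_1)^2}\,e^{-\pi(a+x)^TY(a+x)}.
$$
Summing, and writing $a-b=(a+x)-(b+x)$ in \eqref{E:wp}, we obtain the first two of the bounds
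\begin{equation}\label{E:sup}
\|\theta_\alpha^2\|\le Ce^{-2\pi t\delta(x_1)^2},\qquad \|\wp_{\alpha,v_i}\|\le Ce^{-2\pi t\delta(x_1)^2},\qquad \|\vartheta_{f_j}\|\le C.
\end{equation}
The third follows in the same way from $Y_t\ge Y$.

Let $\psi$ be a smooth function on $\bbR/\bbZ$ with $\psi\le\delta^2$ and $\psi''\le 2$. On the first $k$ copies of $M$, consider the new metric $\|\cdot\|'=\|\cdot\|\,e^{2\pi t\psi(x_1)}$. Since $x_1$ is real linear in $z$, the curvature of this metric is
$$
2\mu-\psi''(x_1)\,\nu,\qquad\text{where }\ \nu=2it\,\partial x_1\wedge\bar\partial x_1.
$$
From $0\le tE_{11}\le Y_t$ we get $0\le\nu\le\mu$, so the curvature is semipositive. Thus, for the new metrics, every term in (R2) is an integral against a positive measure whose mass is independent of $t$. By \eqref{E:sup} the integrands are at most $C$. It follows that $\log\|\Res\|'\le C$.

We now return to the original metrics, one factor at a time. We have $\nu^2=0$ and $\nu\wedge\mu^{g-1}=\frac{\rho_t}g\mu^g$, where $\rho_t=t\,(Y_t^{-1})_{11}$ tends to $1$. The map $x_1$ sends the measure $\mu^g/g!$ to Lebesgue measure on $\bbR/\bbZ$. So (R3) gives
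\begin{align*}
\log\|\Res\|'-\log\|\Res\|
&=2\pi t\sum_{j=0}^{k-1}\int_{A_{\tau_t}}\psi\,(2\mu-\psi''\nu)^j\wedge(2\mu)^{k-1-j}\wedge(2n\mu)^r\\
&=2\pi tN\sum_{j=0}^{k-1}\int_0^1\Big(\psi-\frac{j\rho_t}{2g}\,\psi\psi''\Big)\\
&=2\pi tN\Big(k\int_0^1\psi+\frac{k(k-1)\rho_t}{4g}\int_0^1(\psi')^2\Big).
\end{align*}
The upper limit in the statement is therefore at most
$$
-N\Big(k\int_0^1\psi+\frac{k(k-1)}{4g}\int_0^1(\psi')^2\Big).
$$
Finally, $(\delta^2)''\le2$ as a distribution. By mollifying $\delta^2$ and subtracting small constants, we find admissible functions $\psi$ with $\int\psi\to\frac1{12}$ and $\int(\psi')^2\to\frac13$. This gives the result.
\end{proof}

\section{The Gauss map and semistability}\label{S:ss}

Throughout this section we fix $\tau$ and $\alpha$, write $A=A_\tau$, $\theta=\theta_\alpha$, $\Theta=\Theta_\alpha$ and $R=R_\alpha(\tau)$, and assume
\begin{equation}\label{E:hyp}
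\dim\Sing\Theta\le g-k=r-1.
\end{equation}
Our goal is to show that $R\in\cP$ is semistable for $\SL(V)$. Put $p=k-2$, so that $p+r=g-1$. We give $V$ and $V^*$ the Hermitian metrics defined by $\mu$.

\subsection{The Gauss map is balanced}
Let $\Lambda$ be a resolution of singularities of the closure, in $A\times\bbP(V^*)$, of the graph of the Gauss map $z\mapsto[d\theta(z)]$. We take it to be an isomorphism over the smooth locus of $\Theta$; it may be disconnected. We write $[\xi]$ for a point of $\bbP(V^*)$, and $\omega=dd^c\log|\xi|^2$ for the Fubini--Study form. Forms on $A$ and on $\bbP(V^*)$ are pulled back to $\Lambda$ without change of notation.

\begin{lem}\label{L:class}
For every closed $(r,r)$-form $\beta$ on $A$, we have $\int_\Lambda\omega^p\wedge\beta=\int_A\mu^{p+1}\wedge\beta$.
\end{lem}

\begin{proof}
The derivatives of $\theta$ are sections of $\mathcal O_\Theta(\Theta)$ that generate it away from $\Sing\Theta$. Hence the class of $\mu-\omega$ on $\Lambda$ is that of a divisor lying over $\Sing\Theta$. By \eqref{E:hyp}, $\beta$ restricts to zero on this divisor. Therefore $\int_\Lambda\omega^p\wedge\beta=\int_\Lambda\mu^p\wedge\beta=\int_A\mu^{p+1}\wedge\beta$.
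\end{proof}

The next proposition is the key point of the proof. For a unit vector $u\in V$, let $h_u=|\xi(u)|^2/|\xi|^2$.

\begin{pro}\label{P:bal}
For every unit vector $u\in V$,
$$
\int_\Lambda h_u\,\omega^p\wedge\mu^r=(g-1)!.
$$
\end{pro}

\begin{proof}
Let $u^*=\langle\,\cdot\,,u\rangle$, viewed as a holomorphic one-form on $A$, and put $\mu_u=\frac i2u^*\wedge\overline{u^*}$. We claim that on $\Lambda$
\begin{equation}\label{E:key}
p\,dd^ch_u\wedge\omega^{p-1}\wedge\mu^r+r\,\mu_u\wedge\omega^p\wedge\mu^{r-1}=\big(1-(p+1)h_u\big)\,\omega^p\wedge\mu^r,
\end{equation}
where a term with coefficient zero is omitted.

It suffices to check this at a smooth point $z$ of $\Theta$. The restriction of the Hessian of $\theta$ to $T_z\Theta$ is a complex \emph{symmetric} bilinear form. So it is diagonal, with non-negative entries, in some orthonormal basis of $T_z\Theta$. We therefore have an orthonormal basis $\varepsilon_0,\dots,\varepsilon_{g-1}$ of $V^*$, with $\varepsilon_0=d\theta(z)/|d\theta(z)|$, in which the Gauss map is $[\varepsilon_0+\sum_{j\ge1}w_j\varepsilon_j]$ with
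$$
w_j(z)=0,\qquad dw_j=\kappa_j\varepsilon_j\ \text{ on } T_z\Theta,\qquad\kappa_j\ge0 .
$$
Put $\nu_j=\frac i2\varepsilon_j\wedge\bar\varepsilon_j$, $c_j=\kappa_j^2/\pi$ and $u_j=\varepsilon_j(u)$. All sums below run over $1\le j\le g-1$. We have
$$
h_u=\frac{|u_0+\sum w_ju_j|^2}{1+\sum|w_j|^2}.
$$
Thus $h_u(z)=|u_0|^2$, and on $T_z\Theta$
$$
\mu=\sum\nu_j,\qquad\omega=\sum c_j\nu_j,\qquad
\mu_u\equiv\sum|u_j|^2\nu_j,\qquad dd^ch_u\equiv\sum c_j\big(|u_j|^2-h_u\big)\nu_j .
$$
Here $\equiv$ means equality up to terms $\varepsilon_j\wedge\bar\varepsilon_l$ with $j\ne l$, which do not contribute to \eqref{E:key}.

Let $S_q$ be the $q$-th elementary symmetric function of $c_1,\dots,c_{g-1}$, and let $S_q^{(j)}$ be the same function with $c_j$ omitted. After division by $p!\,r!\,\nu_1\wedge\dots\wedge\nu_{g-1}$, the form $\omega^p\wedge\mu^r$ becomes $S_p$, and the left side of \eqref{E:key} becomes
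$$
\sum c_j\big(|u_j|^2-h_u\big)S^{(j)}_{p-1}+\sum|u_j|^2S_p^{(j)} .
$$
Since $c_jS^{(j)}_{p-1}+S_p^{(j)}=S_p$, $\sum c_jS^{(j)}_{p-1}=pS_p$ and $\sum|u_j|^2=1-h_u$, this equals $(1-(p+1)h_u)S_p$. The claim follows.

Now integrate \eqref{E:key} over $\Lambda$. The first term gives zero by Stokes' theorem. By Lemma \ref{L:class},
$$
(p+1)\int_\Lambda h_u\,\omega^p\wedge\mu^r=\int_A\mu^g-r\int_A\mu_u\wedge\mu^{g-1}=(g-r)\,(g-1)! ,
$$
and $g-r=p+1$.
\end{proof}

\subsection{Semistability}
We adapt the argument of \cite{Zha}. For $\sigma\in\SL(V)$, define on $\bbP(V^*)$
$$
\phi_\sigma=\log\frac{|\xi\circ\sigma|^2}{|\xi|^2},\qquad\omega_\sigma=\omega+dd^c\phi_\sigma\ge0,\qquad
\Psi_\sigma=\phi_\sigma\sum_{j=0}^p\omega^j\wedge\omega_\sigma^{p-j}.
$$
Note that $dd^c\Psi_\sigma=\omega_\sigma^{p+1}-\omega^{p+1}$.

\begin{lem}\label{L:energy}
For every $\sigma\in\SL(V)$ we have $\int_\Lambda\Psi_\sigma\wedge\mu^r\ge0$.
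\end{lem}

\begin{proof}
Multiplying $\sigma$ on the right by a unitary map does not change $\phi_\sigma$. So we may assume $\sigma=e^X$, with $X$ Hermitian of trace zero. For $t\in\bbC$, let $G(t)=\int_\Lambda\Psi_{e^{tX}}\wedge\mu^r$, a smooth function of $\operatorname{Re}t$. The form $\Omega=dd^c\log|\xi\circ e^{tX}|^2$ on $\bbC\times\Lambda$ is semipositive, and $dd^cG$ is the fiber integral of $\Omega^{p+1}\wedge\mu^r$. Hence $G$ is convex on $\bbR$.

Clearly $G(0)=0$. Let $u^{(1)},\dots,u^{(g)}$ be an orthonormal eigenbasis of $X$, with eigenvalues $\ell_1,\dots,\ell_g$. By Proposition \ref{P:bal},
$$
G'(0)=2(p+1)\sum_a\ell_a\int_\Lambda h_{u^{(a)}}\,\omega^p\wedge\mu^r=0.
$$
Therefore $G(1)\ge0$.
\end{proof}

\begin{pro}\label{P:ss}
There is a homogeneous $\SL(V)$-invariant polynomial $I$ on $\cP$, of positive degree, with $I(R)\ne0$.
\end{pro}

\begin{proof}
We must show that $0$ is not in the closure of the orbit of $R$. Let $d\mathbf v$ and $d\mathbf f$ be the invariant probability measures on the products of the unit spheres in $V^{k-1}$ and $W^r$. It is enough to prove that
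$$
m(\sigma):=\iint\log|R(\sigma\mathbf v,\mathbf f)|^2\,d\mathbf v\,d\mathbf f
$$
is bounded below on $\SL(V)$.

For general $\mathbf f$, by Bertini's theorem and \eqref{E:hyp}, the scheme
$$
Z_{\mathbf f}=\Theta\cap\{\vartheta_{f_1}=\dots=\vartheta_{f_r}=0\}
$$
is smooth of dimension $p$ and disjoint from $\Sing\Theta$. The sections $\partial_v\theta$ generate the ample bundle $L=\mathcal O(\Theta)|_{Z_{\mathbf f}}$. So their resultant
$$
Q_{\mathbf f}(\mathbf v)=\Res(\partial_{v_1}\theta,\dots,\partial_{v_{p+1}}\theta)
$$
on $Z_{\mathbf f}$ is not identically zero. Apply (R2) to $R$, with $\theta^2$ and the $\vartheta_{f_j}$ placed first. These cut out the cycle $2Z_{\mathbf f}$, on which $\wp_{\alpha,v}=(\partial_v\theta)^2$. We find
\begin{equation}\label{E:RQ}
|R(\mathbf v,\mathbf f)|=c(\mathbf f)\,\|Q_{\mathbf f}(\mathbf v)\|^{2^k},\qquad c(\mathbf f)>0 .
\end{equation}
In particular $R\ne0$, and $m(\sigma)$ is finite.

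Give $L$ the metric $\|s\|_\sigma=|s|/|d\theta\circ\sigma|$, which has curvature $\omega_\sigma$. At any point of $Z_{\mathbf f}$, the average of $\log\|\partial_{\sigma v}\theta\|_\sigma$ over unit vectors $v$ is a constant depending only on $g$. Write out $\log\|Q_{\mathbf f}(\sigma\mathbf v)\|_\sigma$ by (R2), and in each term integrate first over the vector appearing under the logarithm. We see that $\int\log\|Q_{\mathbf f}(\sigma\mathbf v)\|_\sigma^2\,d\mathbf v$ does not depend on $\sigma$. As $\|\cdot\|_1^2=\|\cdot\|_\sigma^2e^{\phi_\sigma}$, property (R3) gives
$$
\int\log\|Q_{\mathbf f}(\sigma\mathbf v)\|^2_1\,d\mathbf v-\int\log\|Q_{\mathbf f}(\mathbf v)\|^2_1\,d\mathbf v=\int_{Z_{\mathbf f}}\Psi_\sigma .
$$

Let $\eta$ be the pull-back to $A$ of the Fubini--Study form under the embedding by $M^n$. Averaging over $\mathbf f$, and using \eqref{E:RQ} and Crofton's formula, we get
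$$
m(\sigma)-m(1)=2^k\int_\Lambda\Psi_\sigma\wedge\eta^r.
$$
Write $\eta=2n\mu+dd^c\varrho$, with $\varrho$ a smooth function on $A$. By Stokes' theorem,
$$
\int_\Lambda\Psi_\sigma\wedge\big(\eta^r-(2n\mu)^r\big)=\sum_{j=0}^{r-1}\int_\Lambda\varrho\,\big(\omega_\sigma^{p+1}-\omega^{p+1}\big)\wedge\eta^j\wedge(2n\mu)^{r-1-j}.
$$
Each term on the right is the integral of $\varrho$ against a difference of two positive measures whose masses do not depend on $\sigma$. So the right side is bounded, and Lemma \ref{L:energy} shows that $m(\sigma)$ is bounded below.
\end{proof}

\section{Base loci on $\cA_g$}\label{S:proofs}

\subsection{Cusp forms of small slope}

\begin{proof}[Proof of Theorem \ref{teoA}]
Let $\tau_0$ be a period matrix of $(A,\Theta)$, and fix $\alpha$ and $n\ge2$. By Proposition \ref{P:ss}, there is an invariant $I$ of degree $e>0$ such that the holomorphic function
$$
F(\tau)=I(R_\alpha(\tau))
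$$
does not vanish at $\tau_0$. Replacing $I$ by a power, we may assume that $g$ divides $e$. By considering scalar matrices, we see that
$$
I(P^\sigma)=\det(\sigma)^{2eN(k-1)/g}I(P)\qquad\text{for }\sigma\in\GL(V).
$$
Put
$$
w=eN\Big(k+\frac{2(k-1)}g+\frac r{2n}\Big),\qquad b=eN\,\frac{k(g+k-1)}{12g}.
$$
Lemma \ref{L:mod} gives, for $\gamma\in\Sp_{2g}(\bbZ)$,
\begin{equation}\label{E:slash}
(F|_w\gamma)(\tau):=\det(J)^{-w}F(\gamma\tau)=\chi^e\,I\big(R_{\alpha_\gamma}(\tau;\,\cdot\,,U_\gamma\,\cdot\,)\big).
\end{equation}
In particular $F$ transforms under $\Gamma$ by a character. As $g\ge2$, the abelianization of $\Gamma$ is finite \cite{BMS}. After replacing $I$ by a further power, we may assume that $F$ is a modular form of weight $w$ for $\Gamma$.

Let $F_1,\dots,F_l$ be the forms $F|_w\gamma$, for $\gamma\in\Gamma\backslash\Sp_{2g}(\bbZ)$. Their $j$-th elementary symmetric function $G_j$ is a modular form of weight $jw$ for $\Sp_{2g}(\bbZ)$. Since $F(\tau_0)\ne0$, there is a $j\geq1$ with $G_j(\tau_0)\ne0$. By \eqref{E:slash} and Proposition \ref{P:bdry}, for every $\tau$,
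$$
\limsup_{t\to\infty}\frac{\log|G_j(\tau+itE_{11})|}{2\pi t}\le-jb .
$$
Hence all Fourier--Jacobi coefficients of $G_j$ of index less than $jb$ vanish. So $G_j$ is a cusp form of slope at most
$$
\frac wb=s_{g,k}+\frac{6gr}{nk(g+k-1)}.
$$
Letting $n\to\infty$ proves the first assertion.

If $(A,\Theta)$ is indecomposable, then $\Theta$ is irreducible, hence normal by \cite[Thm.~1]{EL}. So the first assertion applies with $k=3$, and $s_{g,3}=12-8/(g+2)$.
\end{proof}

\subsection{Elliptic factors}
We recall three facts from \cite{SB}. The classes $\lambda$ and $D$ are $\bbQ$-Cartier on the projective variety $\Abar_g$. The class $s\lambda-D$ is nef for $s=12$ and ample for $s>12$. The product maps extend to morphisms $\prod_i\Abar_{g_i}\to\Abar_{g}$, where $g=\sum g_i$. Under such a morphism $\lambda$ and $D$ pull back to $\sum\lambda_i$ and $\sum D_i$; for $D$ this is seen at the generic points of the boundary, where $e^{2\pi i\tau_{11}}$ is a local equation. Recall also that $\lambda$ is the pull-back of an ample class on the Satake compactification.

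\begin{lem}\label{L:eff}
Let $Z\subset\Abar_g$ be an irreducible closed subvariety containing a point of $\cA_g$ with no principally polarized elliptic factor. Then $(s_{g,3}\lambda-D)|_Z$ is pseudo-effective.
\end{lem}

\begin{proof}
The image of $\cA_1\times\cA_{g-1}$ is closed in $\cA_g$. So the general point of $Z$ is a product of indecomposable factors of dimensions $g_i\ge2$ (possibly a single factor). Thus $Z$ is the generically finite image of a subvariety $Z'\subset\prod_i\Abar_{g_i}$ containing a point $(x_i)$ with each $x_i\in\cA_{g_i}$ indecomposable.

Let $s>s_{g,3}$ be rational. Since $s_{g_i,3}\le s_{g,3}$ and $\lambda_i$ is semiample, Theorem \ref{teoA} shows that a multiple of $s\lambda_i-D_i$ has a section not vanishing at $x_i$. Hence the pull-back of $s\lambda-D$ to $Z'$ is $\bbQ$-effective. Now let $s$ tend to $s_{g,3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
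This is Lemma \ref{L:eff} with $Z=C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Let $F$ be a cusp form of weight $w$ and vanishing order $b$ that is non-zero at a block diagonal matrix $\operatorname{diag}(\tau_1,\tau')$, with $\tau_1\in\bbH_1$. As a function of $\tau_1$, it is a non-zero modular form of weight $w$ for $\SL_2(\bbZ)$, vanishing to order at least $b$ at the cusp. By the valence formula, $w\ge12b$. Together with the case $k=2$ of Theorem \ref{teoA}, this gives $s(A,\Theta)=12$ on the image of $\cA_1\times\cA_{g-1}$. It also shows that this image lies in the stable base locus of $s\lambda-D$ for every $s<12$.

For the converse, let $B$ be the augmented base locus of the nef class $12\lambda-D$. Since $13\lambda-D$ is ample, $B$ is the stable base locus of $s\lambda-D$ for all rational $s<12$ sufficiently close to $12$. By Nakamaye's theorem \cite{Nak}, in the form of \cite[Thm.~1.4]{Bir}, $B$ is the union of the positive-dimensional subvarieties on which $12\lambda-D$ is not big.

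Let $Z$ be a positive-dimensional subvariety through a point $(A,\Theta)$ with no elliptic factor. Then $\lambda|_Z$ is big, since $Z$ meets $\cA_g$. By Lemma \ref{L:eff},
$$
(12\lambda-D)|_Z=\tfrac8{g+2}\,\lambda|_Z+(s_{g,3}\lambda-D)|_Z
$$
is big. Hence $(A,\Theta)\notin B$, and in particular $s(A,\Theta)<12$.
\end{proof}

\subsection{Pluricanonical maps}
We use the theorem of Tai \cite{Tai}: for $g\ge5$, a modular form of weight $m(g+1)$ vanishing to order at least $m$ at the boundary defines an $m$-canonical form on every smooth projective model of $\cA_g$. Conversely, every $m$-canonical form comes from a modular form of weight $m(g+1)$.

\begin{proof}[Proof of Corollary \ref{corD}]
Let $U$ be the open set in the statement. We have
$$
s_{10,4}=\tfrac{138}{13}<11,\qquad s_{9,5}=\tfrac{636}{65}<10,\qquad s_{8,6}=\tfrac{116}{13}<9.
$$
So by Theorem \ref{teoA} there are finitely many cusp forms $F_i$ of slope less than $g+1$ with no common zero in $U$. Taking powers, we may assume that they have the same weight $w$ and vanish to order at least $b$, where $a:=(g+1)b-w>0$.

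For $l$ large and divisible, the modular forms $G$ of weight $la$ embed $\cA_g$. The products $F_i^lG$ are $lb$-canonical forms. They have no common zero on $U$, and they separate tangent vectors there. They also separate any two points $x\ne x'$ of $U$: choose $i$ with $F_i(x)\ne0$, and $G$ vanishing at $x'$ but not at $x$. More precisely, $\{F_i\neq0\}$ is the preimage of an open subset of projective space, and on it the $lb$-canonical map followed by a linear projection is the embedding given by the forms $G$. Hence the $lb$-canonical map embeds $U$.
\end{proof}

\section{Examples}\label{S:exa}

Lower bounds for $s(A,\Theta)$ come from families. If an irreducible subvariety of $\cA_g$ is swept out by curves $C$ with $D\cdot C=s\,\lambda\cdot C$, then every form of slope less than $s$ vanishes on it.

\begin{exa}
A general pencil of curves of type $(2,g+1)$ on $\bbP^1\times\bbP^1$ has $\lambda=g$ and $8g+4$ irreducible one-nodal fibers. So $s(A,\Theta)\ge8+4/g$ for every hyperelliptic Jacobian. For $g=2$ this equals $s_{2,3}=10$. Thus Theorem \ref{teoA} and Corollary \ref{corC} are sharp for $g=2$.
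\end{exa}

\begin{exa}
A general pencil of plane quartics has $\lambda=3$ and $27$ irreducible one-nodal fibers. Since $s_{3,4}=9$, we get $s(A,\Theta)=9$ for every non-hyperelliptic Jacobian of dimension three, and Theorem \ref{teoA} is again sharp.
\end{exa}

In general, the supremum of $s(A,\Theta)$ over the indecomposable locus of $\cA_g$ lies between $8+4/g$ and $12-8/(g+2)$. We do not know its value for large $g$.

\end{document}
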